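\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newenvironment{proofclaim}{\noindent\emph{Proof.} }{\hfill$\Diamond$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\ee}{\mathrm e}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
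\newcommand{\cW}{\mathcal W}

\title{Clique Decompositions in Random Graphs via Entropy and Resampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $q\ge3$ there is a constant $C$ such that if $p\ge n^{-2/(q+1)}\log^Cn$, then asymptotically almost surely $G(n,p)$ has a $K_q$-packing that misses only linearly many edges. If also $p\le\log^{-C}n$, then the number of missed edges is exactly the lower bound forced by divisibility. We also prove that for $d\ge n^{1-2/(q+1)}\log^Cn$ the random $d$-regular graph asymptotically almost surely has a $K_q$-decomposition, provided the divisibility conditions hold. The exponent $2/(q+1)$ is best possible, and these results confirm conjectures of Yuster up to polylogarithmic factors. The best previous exponents, due to Delcourt, Kelly, and Postle, were $1/3$ for triangles and $1/(q+0.5)$ for $q\ge4$.
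\end{abstract}

\section{Introduction}

A \emph{$K_q$-packing} of a graph $G$ is a set of edge-disjoint copies of $K_q$ in $G$. The uncovered edges form its \emph{leave}, and a packing with empty leave is a \emph{$K_q$-decomposition}. A graph with such a decomposition is \emph{$K_q$-divisible}: $\binom q2$ divides its number of edges and $q-1$ divides all of its degrees. Wilson~\cite{Wi} proved that divisibility suffices for large complete graphs. Keevash~\cite{K14}, and later Glock, K\"uhn, Lo, and Osthus~\cite{GKLO}, extended this to hypergraphs and to dense quasirandom hosts.

In a sparse random graph there is a second obstruction, since an edge may lie in no copy of $K_q$. For the binomial random graph $G(n,p)$ this obstruction disappears asymptotically almost surely (a.a.s.) when $p$ is of order $n^{-2/(q+1)}(\log n)^{1/(\binom q2-1)}$. It is expected that from this point on only divisibility matters.

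\subsection{Clique Packings and Decompositions of Random Graphs}

Yuster made this expectation precise in 2007, both for $G(n,p)$ and for the random $d$-regular graph $G_{n,d}$. He also asked the corresponding questions for larger cliques.

\begin{conj}[Yuster~\cite{Yu}]\label{conj:Yuster}
For fixed $\eps>0$ and $p\ge(1+\eps)\sqrt{(\log n)/n}$, a.a.s.\ some $K_3$-packing of $G(n,p)$ has a leave of at most $3n$ edges. For even $d\gg\sqrt{n\log n}$ with $3\mid dn$, a.a.s.\ $G_{n,d}$ has a $K_3$-decomposition.
\end{conj}

To our knowledge the best bounds so far are the following, obtained by refined absorption.

\begin{thm}[Delcourt, Kelly, and Postle~\cite{DKP}]\label{thm:DKP}
Let $a=3$ if $q=3$ and $a=q+0.5$ if $q\ge4$, and fix $\beta>0$. For $p\ge n^{-1/a+\beta}$, a.a.s.\ some $K_q$-packing of $G(n,p)$ has a leave of at most $(q-2)n+O(1)$ edges. For $d\ge n^{1-1/a+\beta}$ with $(q-1)\mid d$ and $q\mid dn$, a.a.s.\ $G_{n,d}$ has a $K_q$-decomposition.
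\end{thm}

Subsequent progress has concerned the fractional relaxation. Mahabaduge and Simkin~\cite{MS} found fractional triangle decompositions of $G(n,p)$ for $p\ge n^{-4/11+o(1)}$. Joos and Smith~\cite{JS} reached $p\ge n^{-2/(q+1)+o(1)}$ for all $q$, and independently Tran~\cite{Tr} determined the order of the fractional threshold.

We determine the exponent for the integral problems. Our packings also have the smallest leave that divisibility permits, in the following sense from~\cite{DKP}.

\begin{definition}[Optimal packing]
Let $\res(v)\in\{0,\dots,q-2\}$ be the residue of $d_G(v)$ modulo $q-1$. Let $\ell_q(G)$ be the least integer that is congruent to $e(G)$ modulo $\binom q2$ and is at least $\frac12\sum_v\res(v)$. Every leave has at least $\ell_q(G)$ edges, and a $K_q$-packing is \emph{optimal} if its leave has exactly this many.
\end{definition}

Here are our main results.

\begin{thm}\label{thm:Gnp}
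For each $q\ge3$ there exists $C$ such that if $n^{-2/(q+1)}\log^Cn\le p\le\log^{-C}n$, then a.a.s.\ $G(n,p)$ has an optimal $K_q$-packing.
\end{thm}

\begin{thm}\label{thm:Gnd}
For each $q\ge3$ there exists $C$ such that if $d\ge n^{1-2/(q+1)}\log^Cn$, $(q-1)\mid d$, and $q\mid dn$, then a.a.s.\ $G_{n,d}$ has a $K_q$-decomposition.
\end{thm}

Since $\ell_q(G)\le(q-2)n/2+\binom q2$, Theorems~\ref{thm:DKP} and~\ref{thm:Gnp} together give a leave of at most $(q-2)n+O(1)$ edges for \emph{every} $p\ge n^{-2/(q+1)}\log^Cn$. Within its range, Theorem~\ref{thm:Gnp} also answers the question in~\cite{DKP} of whether optimal packings exist.

The exponent cannot be improved, since for $1/n\ll p\ll n^{-2/(q+1)}$ almost all edges lie in no copy of $K_q$. We do not obtain the conjectured power of $\log n$, so Conjecture~\ref{conj:Yuster} in its exact form remains open.

\subsection{The Absorber Barrier}

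The proof of Theorem~\ref{thm:DKP} embeds absorbers of bounded size in the random graph. It is shown in~\cite{DKP} that such absorbers must have rooted density at least $q-1$, and conjectured that the true value is $q$. For $q\ge4$, then, that approach cannot reach the exponent $2/(q+1)$. We use bounded absorbers only as patterns in $K_n$ and never embed them in the random graph. Instead, we absorb a leftover by resampling the whole decomposition of a large random union of cliques.

\section{Proof Overview}\label{s:overview}

An \emph{anti-edge} on a pair $f$ is a copy of $K_q$ containing $f$, with the edge $f$ deleted. Following~\cite{GKLO,BGKLMO,DKP}, we write $\nabla H$ for a graph obtained by replacing each edge of $H$ with an anti-edge. The union of $H$ and $\nabla H$ is a union of copies of $K_q$. The proof has four steps.

\begin{enumerate}[(1)]
\item Set aside the first bite of R\"odl's nibble~\cite{Ro}. Given the rest of the graph, small parts of this bite behave like independent random cliques. We call such packings \emph{fresh}.
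\item Remove an optimal leave and cover almost all of the rest. Using fresh packings, convert the leftover into divisible \emph{pieces} of bounded size.
\item Show that adding a random $\nabla H$, with $H$ divisible and of bounded size, hardly changes the law of the union $Y$ of a fresh packing.
\item Use this to trade $\nabla H$ for some $\nabla H'$, where $H'$ is a copy of $H$ that is present in the graph. Then $H'$ and $\nabla H'$ are covered together.
\end{enumerate}

\subsection{Entropy}

A clique of $Y$ is either a member of the packing, or is formed accidentally from edges of several members. We show that $Y$ has so many decompositions that one can hardly tell the two cases apart. In the typical accidental case, deleting the clique $Q$ leaves behind a copy of $\nabla Q$, and this yields Step (3).

The entropy count is a version of the random-order arguments of Radhakrishnan~\cite{Ra} and of Linial and Luria~\cite{LL}. The ideas of deducing nearly uniform marginals from nearly maximal entropy, and of comparing an arbitrary vertex with a typical one, come from Johansson, Kahn, and Vu~\cite{JKV}.

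\subsection{Resampling}

The error in Step (3) is only polylogarithmically small, while there are polynomially many pieces, so we cannot add up the errors. We therefore perform each trade by a Metropolis step~\cite{Me}, which preserves the law of $Y$ exactly. A rejected trade merely leaves a new piece. The number of pieces decays geometrically over polylogarithmically many rounds, each of which uses its own fresh packings. Resampling a planted object from its conditional law also underlies the proof of the spread lemma by Mossel, Niles-Weed, Sun, and Zadik~\cite{MNSZ}.

\subsection{Outline of Paper}

Section~\ref{s:prelim} collects notation and known results. In Section~\ref{s:fresh} we find the fresh packings, and in Section~\ref{s:entropy} we carry out Step (3). Section~\ref{s:select} selects the graphs $H$ and $H'$, and Section~\ref{s:exchange} performs the trades. Section~\ref{s:leave} finds an optimal leave. We prove the main theorems in Section~\ref{s:main} and conclude in Section~\ref{s:conc}.

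\section{Preliminaries}\label{s:prelim}

\subsection{Notation and Definitions}

Fix $q\ge3$ and put $r=\binom q2$. Implicit constants depend only on $q$, and $n$ is large. A probability is \emph{negligible} if it is $n^{-\omega(1)}$. By Markov's inequality, an event of negligible probability also has negligible conditional probability given any information, except with negligible probability.

A \emph{clique} is a $q$-subset of $[n]$, identified with the complete graph on it. A \emph{packing} is a set of edge-disjoint cliques, and \emph{divisible} means $K_q$-divisible. We identify graphs with vectors in $\mathbb Z^{\binom{[n]}2}$ and write $\partial\cT=\sum_{Q\in\cT}Q$. A vector is \emph{decomposable} if it is a sum of cliques, so a decomposable graph has a $K_q$-decomposition. We let $\nabla H$ denote a sum of one anti-edge on each edge of $H$. Thus $H+\nabla H$ is decomposable, and if $H$ is divisible then $\nabla H$ satisfies the divisibility conditions.

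From now on $G$ is $G(n,p)$, or is $G_{n,d}$ with $p=d/n$, where
\[n^{-2/(q+1)}\log^Cn\le p\le\log^{-C}n.\]
In both cases $G$ is uniform given its degree sequence. We set
\[\delta=\log^{-3}n,\qquad\eps=\log^{-6}n,\qquad\xi=\log^{-36}n,\qquad\gamma=\log^{-45}n,\]
\[D=\tbinom{n-2}{q-2}p^{r-1},\qquad p_0=\gamma^2p,\qquad\rho=p_0\big/\tbinom{n-2}{q-2}.\]
Note that $r-1=(q-2)(q+1)/2$. By taking $C$ large, we may assume that $1/p$, $D$, and $\omega:=np_0^{(q+1)/2}$ exceed any fixed power of $\log n$. For $2\le w\le q$ we have
\begin{equation}\label{eq:density}
n^{2-w}\le\omega^{2-w}p_0^{\binom w2-1}.
\end{equation}

We use the Chernoff, Janson, and Freedman inequalities and Shearer's entropy lemma in their standard forms. We also use that if $X_1,X_2,\dots\in[0,b]$ is an adapted sequence, then except with negligible probability
\begin{equation}\label{eq:mart}
\sum_jX_j\le2\sum_j\EE[X_j\mid\text{past}]+b\log^2n.
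\end{equation}
This follows from the inequality $\ee^x\le1+2x$ on $[0,1]$.

\subsection{Previous Results}

Part (a) below is due to Barber, K\"uhn, Lo, and Osthus~\cite{BKLO}. Part (b) is a special case of the omni-absorber theorem of Delcourt and Postle~\cite{DP}.

\begin{thm}\label{thm:abs}
\begin{enumerate}[(a)]
\item Every divisible graph $H$ has an \emph{absorber}: a graph $A$, possibly with further vertices, in which $V(H)$ is independent and such that $A$ and $H+A$ have $K_q$-decompositions.
\item There is $C'$ such that for every divisible $L\subseteq K_n$ with $\Delta(L)\le n/C'$, some $A\subseteq K_n-L$ has $A$ and $L+A$ decomposable and $\Delta(A)\le C'\max\{\Delta(L),\sqrt n\log n\}$.
\end{enumerate}
\end{thm}

\begin{thm}[Ehard, Glock, and Joos~\cite{EGJ}]\label{thm:EGJ}
Let $k\ge2$, $b\in(0,1)$, and $b'=b/(50k^2)$, and let $\Delta$ be large. Consider a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-b}$, and at most $\exp(\Delta^{b'^2})$ edges. Given at most $\exp(\Delta^{b'^2})$ sets of edges, each of size at least $\Delta^{1+b}$, some matching contains $(1\pm\Delta^{-b'})|W|/\Delta$ edges of each given set $W$.
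\end{thm}

\begin{thm}[Dudek, Frieze, Ruci\'nski, and \v Sileikis~\cite{DFRS}]\label{thm:DFRS}
There is $C'$ such that if $C'(d/n+(\log n)/d)^{1/3}\le\eta<1$ and $m=(1-\eta)nd/2$ is an integer, then $G(n,m)$ and $G_{n,d}$ can be coupled so that a.a.s.\ $G(n,m)\subseteq G_{n,d}$.
\end{thm}

\subsection{Clique Counts}

Let $c=1/(2q)$. For a vertex set $W$, let $x(W)$ count the cliques $Q\supseteq W$ such that every edge of $Q$ not inside $W$ lies in $G$. Call $G$ \emph{tame} if $x(W)\le(1+\gamma^2)D$ whenever $|W|=2$ and $x(W)\le D^{1-c}$ whenever $|W|\ge3$.

\begin{lem}\label{lem:tame}
Except with negligible probability, $G$ is tame. Moreover, a.a.s.\ every degree is $(1\pm\gamma^2)np$ and $x(W)\ge(1-\gamma^2)D$ for every pair $W$.
\end{lem}
\begin{proof}
Every set $S$ of polylogarithmically many edges satisfies $\PP(S\subseteq G)\le((1+O(p))p)^{|S|}$. For $G_{n,d}$ this is the usual switching~\cite{Mc}: given some of the edges of $S$, replacing a further edge $uv$ and an edge $xy$ by $ux$ and $vy$ can be done in $nd-O(d^2)$ ways and undone in at most $d^2$ ways.

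Put $E_w=\binom{n-w}{q-w}p^{r-\binom w2}=\Theta((np^{(q+w-1)/2})^{q-w})$. Then $E_2=D$, and $E_w=O(D^{1-2c})$ for $3\le w\le q$. Let $k=\lceil\gamma^{-3}\rceil$. Choose $k$ cliques containing $W$ one at a time, grouping the choices by their intersection with the vertices already used. This gives
\[\EE\,x(W)^k\le\big((1+O(p))E_{|W|}+O(k^qD^{1-2c})\big)^k,\]
and tameness follows from Markov's inequality.

The degree bounds follow from the Chernoff bound. In $G(n,(1-\gamma^3)p)$, Janson's inequality shows that $x(W)<(1-\gamma^2)D$ has probability $\exp(-\Omega(\gamma^4D^{2c}))$. This graph embeds a.a.s.\ in $G$, by Theorem~\ref{thm:DFRS} in the regular case.
\end{proof}

\section{Fresh Packings inside Random Graphs}\label{s:fresh}

Let $M$ be a constant that is large in terms of $q$. Our cliques will carry colors from a specified set.

\begin{definition}[Fresh packing]
Let $\Delta(F)\le2np$. A random packing $\cT$ of $K_n-F$ by colored cliques is \emph{fresh outside $F$} if every packing $\cS$ of $K_n-F$ by at most $M$ colored cliques satisfies
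\begin{equation}\label{eq:fresh}
\sum_{\cU}\Big|\PP(\cS\subseteq\cT,\ \cT\setminus\cS=\cU)-\rho^{|\cS|}\,\PP(\cT=\cU)\Big|\le\xi\rho^{|\cS|}.
\end{equation}
\end{definition}

In particular $\PP(\cS\subseteq\cT)=(1\pm\xi)\rho^{|\cS|}$. Given $\cS\subseteq\cT$, the law of $\cT\setminus\cS$ is within $O(\xi)$ of that of $\cT$ in total variation. The upper bound $(1+\xi)\rho^{|\cS|}$ holds for every set $\cS$ of at most $M$ colored cliques, since otherwise the probability is zero.

We construct fresh packings as follows. Let $\Pi$ contain each clique of $G$ independently with probability $\theta=\gamma/D$. Let $\cT^*$ consist of the members of $\Pi$ that share no edge with another member, and put $G_0=G-\partial\cT^*$. Let $R=O(\log^8n)$. Independently give each member of $\cT^*$ at most one color from $[R]$, each color having probability $\gamma$. Write $\cT_J$ for the cliques with a color in $J$. Finally, let $\cI$ consist of $G_0$ and the degree sequence of $G$.

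\begin{lem}\label{lem:bite}
A.a.s.\ the following hold; both are properties of $\cI$.
\begin{enumerate}[(a)]
\item Every vertex lies in $(1\pm O(\gamma))\gamma np/(q-1)$ members of $\cT^*$.
\item For every $F_0\subseteq G_0$ with $\Delta(F_0)\le2q$, some packing of $G_0-F_0$ has a leave of maximum degree $O(np_0)$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $G$ as in Lemma~\ref{lem:tame}. By the Chernoff bound, each vertex $v$ lies in $(1\pm O(\gamma^2))\gamma np/(q-1)$ members of $\Pi$. Reveal $\Pi$ one clique at a time, starting with the cliques at $v$. Call a clique \emph{blocked} if it shares an edge with an earlier member of $\Pi$ containing $v$. Only $O(\gamma npD)$ cliques are blocked, so by~\eqref{eq:mart} only $O(\gamma^2np)$ blocked cliques belong to $\Pi$. Each of these accounts for at most $r+1$ members of $\Pi\setminus\cT^*$ at $v$: itself, and at most $r$ cliques that until then met no other member. So $v$ lies in $O(\gamma^2np)$ members of $\Pi\setminus\cT^*$, which proves (a). It also shows that the graph $G_1=G\setminus\bigcup\Pi$ has $\Delta(G_0-G_1)=O(np_0)$.

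For an edge $f$ of $G$, let $X$ count the cliques of $G$ on $f$ that share no edge with a member of $\Pi$ avoiding $f$. If $f\in G_1$, then $X$ is the number of cliques of $G_1$ on $f$. By tameness $\EE X=(1-(r-1)\gamma\pm O(\gamma^2))D$. Each clique affects $X$ by at most $rD^{1-c}$, and these effects sum to $O(D^2)$. By Freedman's inequality, $X=\EE X\pm\gamma^2D$ except with probability $\exp(-\Omega(\gamma^4D^c))$. Hence, for a common value $\Delta=\Theta(D)$, every edge of $G_1$ lies in between $(1-O(\gamma^2))\Delta$ and $\Delta$ cliques of $G_1$.

Deleting $F_0$ destroys $O(D+npD^{1-c})=O(\gamma^2npD)$ cliques at each vertex. Apply Theorem~\ref{thm:EGJ}, with $b=c/2$, to the hypergraph whose edges are the edge sets of the cliques of $G_1\setminus F_0$. The given sets are the sets of cliques at each vertex. The resulting packing covers $(1-O(\gamma^2))d_{G_1}(v)$ edges at every $v$, proving (b).
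\end{proof}

\begin{lem}\label{lem:fresh}
A.a.s.\ $\cI$ has the following property. Let $J,J'\subseteq[R]$ be disjoint. Given $\cI$, except with negligible probability over $\cT_J$, the law of $\cT_{J'}$ given $\cI$ and $\cT_J$ is fresh outside $G_0+\partial\cT_J$.
\end{lem}
\begin{proof}
Condition on a value of $\cI$ for which the degrees are $(1\pm\gamma^2)np$, Lemma~\ref{lem:bite}(a) holds, and $G$ is tame except with negligible probability. This fixes the number of members of $\cT^*$ at each vertex.

Let $\kappa(\cdot)$ count the cliques in a graph. A packing $\cU$ of $G$ equals $\cT^*$ exactly when three things happen: $\cU\subseteq\Pi$; no other member of $\Pi$ has an edge in $\partial\cU$; and each member of $\Pi$ inside $G-\partial\cU$ shares an edge with another such member. The probability of the last event depends only on $G-\partial\cU$. Hence, on the packings of $K_n-G_0$ with the prescribed degrees,
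\begin{equation}\label{eq:law}
\PP(\cT^*=\cU)\ \text{ is proportional to }\ (1-\theta)^{\kappa(G_0+\partial\cU)}.
\end{equation}

Write $\cT=\cT_{[R]}$. Given $\cT=\cU$, the law of $\cT^*$ is its law given $\cU\subseteq\cT^*$ (ignoring colors). For $\cS$ edge-disjoint from $\cU$,
\begin{equation}\label{eq:ratio}
\frac{\PP(\cT=\cU\cup\cS)}{\PP(\cT=\cU)}=\Big(\frac\gamma{1-R\gamma}\Big)^{|\cS|}\PP(\cS\subseteq\cT^*\mid\cU\subseteq\cT^*).
\end{equation}
Call $\cU$ \emph{good} if each vertex lies in at most $Rnp_0$ of its members and, given $\cT=\cU$, the probability that $G$ is not tame is negligible. Then $\cT$ is good except with negligible probability. Put $\rho^*=\rho/\gamma$.

\begin{claim}
If $\cU$ is good and $\cS$ is a packing of $K_n-G_0-\partial\cU$ with $|\cS|\le M$, then $\PP(\cS\subseteq\cT^*\mid\cU\subseteq\cT^*)=(1\pm O(R\gamma))(\rho^*)^{|\cS|}$.
\end{claim}
\begin{proofclaim}
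We treat the cliques of $\cS$ in turn, conditioning on the earlier ones. By induction these have probability $n^{-O(1)}$, so $G$ is still tame except with negligible probability. Call a member of $\cT^*$ \emph{free} if we have not conditioned on it. Each vertex lies in $(1\pm O(R\gamma))\rho^*n^{q-1}/(q-1)!$ free cliques.

Let $Q=\{v_1,\dots,v_q\}$ be the current clique. Let $\mathcal E_1$ be the event $Q\in\cT^*$, and let $\mathcal E_2$ be the event that $Q$ has no edge in $\partial\cT^*$. A \emph{switching} is given by vertices $x_{ijk}$ with $i\in[q]$, $j\in[q-1]$, and $0\le k\le q-1$. It replaces the free cliques
\[Q\quad\text{and}\quad\{x_{ijk}:k\}\ \ (\text{all }i,j)\]
by the cliques
\[\{v_i\}\cup\{x_{ij0}:j\}\ \ (\text{all }i)\quad\text{and}\quad\{x_{ijk}:i\}\ \ (\text{all }j\text{ and all }k\ge1),\]
or conversely. It is allowed if the new sets form a packing of $K_n-G$. Switchings preserve degrees and pass between $\mathcal E_1$ and $\mathcal E_2$.

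From a state in $\mathcal E_1$, we choose $q(q-1)$ ordered free cliques. From a state in $\mathcal E_2$, we choose an ordered free clique starting at each $v_i$, and $(q-1)^2$ further ordered free cliques. Make these choices uniformly and independently. Every new edge outside $Q$ then has an end that is nearly uniform in $[n]$ and independent of its other end. So the switching is allowed with probability $1-O(p)$. Up to factors $1\pm O(R\gamma)$, the numbers of switchings from the two kinds of state are therefore
\[(\rho^*n^q)^{q(q-1)}\qquad\text{and}\qquad(\rho^*n^{q-1})^q(\rho^*n^q)^{(q-1)^2}.\]

If the graph at either end of a switching is tame, then $\kappa$ changes by $O(D)$. Indeed, each clique gained or lost is counted by $x(W)$, where $W$ is its set of switched vertices and $|W|\ge2$. So the weight~\eqref{eq:law} changes by a factor $1\pm O(\gamma)$. Double counting these switchings gives $\PP(\mathcal E_1)=(1\pm O(R\gamma))\rho^*\PP(\mathcal E_2)$ up to a negligible error. The same argument shows that any given clique is a free member of $\cT^*$ with probability at most $2\rho^*$. Hence $\PP(\mathcal E_2)=1-O(p)$.
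\end{proofclaim}

Now condition on a value of $\cT_J$ given which $\cT$ is still good except with negligible probability. Let $\cS$ be a packing of $K_n-G_0-\partial\cT_J$ by at most $M$ cliques with colors in $J'$. We bound the sum in~\eqref{eq:fresh} for the whole of $\cT$, since restricting to the colors in $J'$ can only decrease it.

By the claim and~\eqref{eq:ratio}, the good $\cU$ that are edge-disjoint from $\cS$ contribute $O(R\gamma)\rho^{|\cS|}$. The ratio~\eqref{eq:ratio} is always at most $1$, so the $\cU$ that are not good contribute a negligible amount. These two facts also show that each clique with a color outside $J$ lies in $\cT$ with probability at most $3\rho$. So the $\cU$ that share an edge with $\cS$ contribute $O(Rp_0)\rho^{|\cS|}$. The total is at most $\xi\rho^{|\cS|}$.
\end{proof}

\section{An Entropy Theorem}\label{s:entropy}

In this section $\cT$ is fresh outside $F$ and has a single color, and $Y=\partial\cT$. For a graph $H$, let
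\[\tau(H)=d_{\rm TV}(Y+\nabla H,\ Y),\]
where the anti-edges are chosen uniformly, independently of each other and of $\cT$. We write $\HH$ for entropy. We repeatedly use that an indicator with mean $y$ has entropy at most $y\log(\ee/y)$.

\begin{thm}\label{thm:entropy}
For every vertex $v$, the average of $\tau(Q)$ over the cliques $Q\ni v$ is $O(\delta)$.
\end{thm}
\begin{proof}
Put $N=\rho\binom nq$, $d_0=qN/n$, and $D_0=p_0^r/\rho=\Theta(\omega^{q-2})$. Let $s=\lceil\log^9n\rceil$ and $m=s^2$. Give each member of $\cT$ an independent uniform label from $[m]$. Let $\cB_j$ be the set of members with label $j$, and let $Y_j=\partial(\cB_1\cup\dots\cup\cB_j)$. Let $\cB^u$ be the set of members of $\cB_m$ containing $u$.

\begin{claim}\label{cl:count}
Every clique $Q$ satisfies $\PP(Q\subseteq Y_j)\le(1+O(\xi))(p_0j/m)^r$.
\end{claim}
\begin{proofclaim}
The members of $\cT$ covering $Q$ partition its edges into complete graphs. By freshness, the partition into single edges contributes at most $(1+\xi)(p_0j/m)^r$. A part on $w\ge3$ vertices contributes a factor $O(p_0n^{2-w})=O(p_0^{\binom w2}/\omega)$, by~\eqref{eq:density}. So the other partitions contribute $O(p_0^r/\omega)\le\xi(p_0/m)^r$.
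\end{proofclaim}

\begin{claim}\label{cl:couple}
Let $\cA$ be the set of all cliques, or the set of cliques meeting a given pair of vertices. Let $\cT'$ be obtained from $\cT\setminus\cA$ by adding each member of $\cA$ independently with probability $\rho$. Then $\cT$ and $\cT'$ can be coupled so that $\EE|\cT\triangle\cT'|=O(\xi\rho|\cA|)$.
\end{claim}
\begin{proofclaim}
Reveal $\cT\setminus\cA$, and then decide each $Q\in\cA$ in turn, using one uniform variable for both $\cT$ and $\cT'$. By convexity, the decisions differ with probability at most $\EE\big|\PP(Q\in\cT\mid\cT\setminus\{Q\})-\rho\big|$. By~\eqref{eq:fresh} this is $O(\xi\rho)$ if $Q$ has no edge in $F$. Otherwise it is $\rho$, but such cliques form an $O(p)$ fraction of $\cA$.
\end{proofclaim}

Label $\cT'$ too, giving common members the same label. A random subset of a set of size $n^{O(1)}$ with expected size $x\ge1$ has entropy $O(x\log n)$. Any tuple formed from $Y$, the $\cB_j$, and the $\cB^u$ is determined by its counterpart for $\cT'$ together with the labeled difference, and conversely. Hence
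\begin{equation}\label{eq:lip}
\text{replacing $\cT$ by $\cT'$ changes the entropy of such a tuple by }O(\xi\rho|\cA|\log n).
\end{equation}

\begin{claim}\label{cl:global}
$\HH(\cB_m\mid Y)\ge\frac Nm\big(\log(\ee mD_0)-O(\delta^2)\big)$.
\end{claim}
\begin{proofclaim}
By~\eqref{eq:lip} with $\cA$ the set of all cliques, $\HH(\cB_1,\dots,\cB_m)\ge N\log(\ee m/\rho)-O(N/m)$. Each pair lies in $Y$ with probability at most $(1+\xi)p_0$, and $\binom n2p_0=rN$. So $\HH(Y)\le rN\log(\ee/p_0)+O(N/m)$. Put $h_j=\frac Nm\log(\ee mD_0(j/m)^r)$. Subtracting and using Stirling's formula, we obtain
\begin{equation}\label{eq:chain}
\sum_{j=1}^m\HH(\cB_j\mid Y,\cB_{j+1},\dots,\cB_m)\ge N\log(\ee mD_0)-rN-O\Big(\frac Nm\Big)\ge\sum_{j=1}^mh_j-O\Big(\frac{N\log m}m\Big).
\end{equation}

Let $b_Q=\PP(Q\in\cB_j)$, which is either $0$ or $(1\pm\xi)\rho/m$. The conditioning in the $j$th term determines $Y_j$, and $Q\in\cB_j$ implies $Q\subseteq Y_j$. So by Claim~\ref{cl:count} that term is at most
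\[\sum_Qb_Q\log\frac{\ee\,\PP(Q\subseteq Y_j)}{b_Q}\le h_j+O(N/m^2).\]
It is also at most $\HH(\cB_j\mid Y)=\HH(\cB_m\mid Y)$. In~\eqref{eq:chain}, use the first bound for $j\le m-s$ and the second for $j>m-s$. This gives
\[s\,\HH(\cB_m\mid Y)\ge\sum_{j>m-s}h_j-O\Big(\frac{N\log m}m\Big)\ge\frac{sN}m\Big(\log(\ee mD_0)-O\Big(\frac{\log m}s\Big)\Big),\]
as required.
\end{proofclaim}

\begin{claim}\label{cl:vertex}
$\HH(\cB^v\mid Y)\ge\frac{d_0}m\big(\log(\ee mD_0)-O(\delta^2)\big)$.
\end{claim}
\begin{proofclaim}
By Shearer's lemma, $\sum_u\HH(\cB^u\mid Y)\ge q\,\HH(\cB_m\mid Y)$. So by Claim~\ref{cl:global} the bound holds for some vertex $u$. Let $\cA$ be the set of cliques meeting $\{u,v\}$. The law of $\cT'$ is invariant under transposing $u$ and $v$. By~\eqref{eq:lip}, it follows that $\HH(\cB^u\mid Y)$ and $\HH(\cB^v\mid Y)$ differ by $O(\xi d_0\log n)=O(\delta^2d_0/m)$.
\end{proofclaim}

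Define two measures on the pairs $(y,Q)$ with $Q\ni v$ by
\[\alpha(y,Q)=\PP(Y=y,\ Q\in\cT),\qquad\beta(y,Q)=\PP(Y=y,\ Q\subseteq Y)/D_0.\]
Their total masses satisfy $|\alpha|=(1\pm O(\xi))d_0$ and, by Claim~\ref{cl:count}, $|\beta|\le(1+O(\xi))d_0$. With $x_Q=\PP(Q\in\cT\mid Y)$, subadditivity gives
\[\HH(\cB^v\mid Y)\le\sum_{Q\ni v}\EE\Big[\frac{x_Q}m\log\frac{\ee m}{x_Q}\Big]=\frac1m\Big(|\alpha|\log(\ee mD_0)-\sum\alpha\log\frac\alpha\beta\Big).\]
By Claim~\ref{cl:vertex}, we deduce that $\sum(\alpha\log(\alpha/\beta)-\alpha+\beta)=O(\delta^2d_0)$. Each summand is at least $(\sqrt\alpha-\sqrt\beta)^2$, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:ab}
\sum|\alpha-\beta|=O(\delta d_0).
\end{equation}

It remains to identify the two measures. Let $Q\ni v$ have no edge in $F$. By~\eqref{eq:fresh},
\[\sum_y\big|\alpha(y,Q)-\rho\,\PP(Y+Q=y)\big|\le\xi\rho.\]
For all but an $O(p)$ fraction of the $\binom{n-2}{q-2}^r$ choices of $\nabla Q$, the cliques $f+\nabla f$ with $f\in E(Q)$ form a packing $\cS$ of $K_n-F$. The corresponding events $\cS\subseteq\cT$ are disjoint, and each implies $Q\subseteq Y$. Their total probability is $(1\pm O(\xi))p_0^r$, so by Claim~\ref{cl:count} the rest of the event $Q\subseteq Y$ has probability $O(\xi p_0^r)$. Summing~\eqref{eq:fresh} over these $\cS$ and dividing by $D_0$, we obtain
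\[\sum_y\big|\beta(y,Q)-\rho\,\PP(Y+Q+\nabla Q=y)\big|=O(\xi\rho).\]
Therefore $2\rho\,\tau(Q)\le\sum_y|\alpha(y,Q)-\beta(y,Q)|+O(\xi\rho)$. There are $d_0/\rho$ cliques at $v$, and an $O(p)$ fraction of them have an edge in $F$. The theorem now follows from~\eqref{eq:ab}.
\end{proof}

\begin{cor}\label{cor:entropy}
Let $H$ be the image of a divisible graph of bounded size under a uniformly random injection into $[n]$, possibly conditioned on the image of one vertex. Then $\EE\,\tau(H)=O(\delta)$.
\end{cor}
\begin{proof}
Adding an independent vector does not increase total variation distance. Hence $\tau(H_1+H_2)\le\tau(H_1)+\tau(H_2)$ and $\tau(H_1)\le\tau(H_1+H_2)+\tau(H_2)$. Extend the injection at random to a fixed absorber $A$ for $H$. Then $\tau(H)\le\sum\tau(Q)$, summed over the cliques in fixed decompositions of $A$ and $H+A$. Up to $O(1/n)$ in total variation, each such $Q$ is uniform among all cliques or among those at a given vertex. Now apply Theorem~\ref{thm:entropy}.
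\end{proof}

\section{A Selection Lemma}\label{s:select}

A \emph{piece} is a nonempty divisible graph with at most $r^3$ edges and no isolated vertices. A \emph{demand} is a piece or a single edge, and its vertices are its \emph{roots}. A family of demands is \emph{admissible} if they are edge-disjoint and each vertex is a root of at most $\Lambda:=np_0\log^3n$ of them.

\subsection{Templates and Gadgets}

For each isomorphism type of demand we fix a \emph{template}, built from the roots and new vertices. It contains a \emph{spine}, which is a union of edge-disjoint \emph{blocks}. Its \emph{support} $\cS$ consists of one clique $g+\nabla g$ for each edge $g$ of the spine. Within a template, each edge receives at most one anti-edge, which uses $q-2$ new vertices. So $\nabla$ is unambiguous there.

For a single edge $f$, the spine is the one block $\nabla f$.

For a piece $P$, let $P'=\nabla P$, and let $A$ be an absorber for $P'$ with no isolated new vertices. Fix decompositions $\cQ^+$ of $P'+A$ and $\cQ^-$ of $A$. No edge of $P'+A$ joins two roots, so each of these cliques contains at most one root. The blocks are, in order:
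\begin{itemize}
\item the anti-edges of $P'$;
\item the anti-edges of $\nabla A$;
\item an edge $g_Q$ for each $Q\in\cQ^+$, and a clique $Q'$ for each $Q\in\cQ^-$. Each of these contains the root of $Q$, if there is one, and its other vertices are new.
\end{itemize}
For $Q\in\cQ^+$, put $Q'=g_Q+\nabla g_Q$. Since $\nabla P'+\nabla A=\sum_{Q\in\cQ^+}\nabla Q$ and $\nabla\nabla A=\sum_{Q\in\cQ^-}\nabla\nabla Q$, we have
\[P+\partial\cS=(P+P')+\sum_{Q\in\cQ^+}(\nabla Q+Q')+\sum_{Q\in\cQ^-}(\nabla\nabla Q+\nabla Q'+Q').\]
List the triples $(Q,Q',0)$ for $Q\in\cQ^+$ and $(\nabla Q,\nabla Q',Q')$ for $Q\in\cQ^-$ as $(H_k,H_k',E_k)$, for $k=1,2,\dots$. Then
\begin{equation}\label{eq:template}
P+\partial\cS=(P+P')+\sum_k(\nabla H_k+H_k'+E_k).
\end{equation}
Here $P+P'$, $E_k$, and $H_k'+E_k$ are decomposable, and $\nabla H_k$ is a piece. The graphs $H_k$ and $H_k'$ are divisible and contain at most one root. Some permutation of the non-root vertices interchanges them.

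Let $k_0$ be the largest number of triples in a template. We take $M\ge r$ to be at least twice the size of every support. A \emph{gadget} $\sigma$ for a demand is an injection of its template into $[n]$ that fixes the roots. We write $\cS(\sigma)$ for the image of the support. Given an admissible family indexed by $i\in[t]$, let $u_i$ be the uniform law on the gadgets for demand $i$.

\begin{lem}\label{lem:spread}
Every nonempty set $\cJ$ of cliques satisfies $\sum_iu_i(\{\sigma:\cJ\subseteq\cS(\sigma)\})=O(\rho^{|\cJ|}\log^3n)$.
\end{lem}
\begin{proof}
There are $O(1)$ ways to choose a template, a set $J$ of $|\cJ|$ spine edges, and a map sending the corresponding support cliques onto $\cJ$. Fix these. Each non-root vertex with a prescribed image contributes a factor $O(1/n)$. The new vertices of $\nabla J$ therefore contribute $O((\rho/p_0)^{|J|})$. It suffices to show that the vertices of $J$ contribute $O(p_0^{|J|}\log^3n)$, summed over $i$.

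Suppose that the first block meeting $J$ does so in a graph $J'$ on $w$ vertices. If $J'$ contains no root or one root, then there are at most $n\Lambda$ or $\Lambda$ choices of $i$, respectively. So $J'$ contributes $O(\Lambda n^{1-w})$, which is $O(p_0^{\binom w2}\log^3n)$ by~\eqref{eq:density}. If $J'$ contains two roots, then they form an edge of the demand, so they determine $i$ and are not adjacent in $J'$. Then $J'$ contributes $O(n^{2-w})=O(p_0^{\binom w2-1})$. In both cases the contribution is $O(p_0^{e(J')}\log^3n)$.

If $J$ uses $j$ of the vertices introduced with a later block, then it has at most $j(q+1)/2$ edges in that block. These vertices occur in no earlier block, and they contribute $O(n^{-j})=O(p_0^{j(q+1)/2})$. Multiplying the bounds proves the lemma.
\end{proof}

\subsection{Selecting Gadgets}

Let $\cT$ be fresh outside $F$ with colors $0,1,\dots,k_0$. Write $\cT_k$ for the cliques of color $k$, and put $\cW=\cT\setminus\cT_0$. Independently \emph{propose} each pair $(i,\sigma)$ such that $\cS(\sigma)\subseteq\cT_0$, with probability $\eps u_i(\sigma)\rho^{-|\cS(\sigma)|}$. This is at most $1$ by Lemma~\ref{lem:spread}.

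\emph{Select} a proposal if no other proposal has the same index $i$ or shares a support clique with it. Let $Z_i$ be the gadget selected for demand $i$, or $*$ if there is none. Write $Z_{-i}=(Z_j)_{j\ne i}$.

\begin{lem}\label{lem:select}
For each $i$ we have $\PP(Z_i=\sigma)\le2\eps u_i(\sigma)$ for every gadget $\sigma$, and
\[\sum_{\sigma,z,w}\big|\PP(Z_i=\sigma,\,Z_{-i}=z,\,\cW=w)-\eps u_i(\sigma)\,\PP(Z_{-i}=z,\,\cW=w)\big|=O(\eps\delta),\]
where $\sigma$ ranges over gadgets. In particular $\PP(Z_i\ne*)=(1\pm O(\delta))\eps$.
\end{lem}
\begin{proof}
Every edge of a support has a non-root end. So the gadgets whose support has an edge in $F$ have $u_i$-measure $O(p)$, and they are never proposed. Any other gadget $\sigma$ is proposed with probability $(1\pm\xi)\eps u_i(\sigma)$. Condition on this event, and put $\cS=\cS(\sigma)$.

By freshness, a support $\cS'$ now lies in $\cT_0$ with probability at most $2\rho^{|\cS'\setminus\cS|}$. By Lemma~\ref{lem:spread}, the expected number of other proposals that have index $i$ or share a clique with $\cS$ is at most
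\[2\eps+\sum_{\emptyset\ne\cJ\subseteq\cS}2\eps\rho^{-|\cJ|}\sum_ju_j(\{\sigma':\cJ\subseteq\cS(\sigma')\})=O(\delta).\]
If there are none, then $Z_i=\sigma$, and $(Z_{-i},\cW)$ is what the same rule produces from $\cT\setminus\cS$. The law of $\cT\setminus\cS$ is within $O(\xi)$ of the unconditioned law of $\cT$. Summing over $\sigma$ proves the lemma.
\end{proof}

\section{An Exchange Lemma}\label{s:exchange}

The next lemma is the reason that errors do not accumulate.

\begin{lem}\label{lem:exchange}
Let $Y,V_1,\dots,V_t$ be random variables with finite ranges. Suppose that $Y$ is always decomposable, and that each $V_i$ is either $*$ or a triple $(H_i,H_i',X_i)$, where $H_i,H_i'$ are graphs and $X_i$ has the form $\nabla H_i$. Define
\[\phi_i(y,H,H',z)=\PP(V_i\ne*,\ Y+X_i=y,\ H_i=H,\ H_i'=H',\ V_{-i}=z).\]
Using further randomness, one can choose $I\subseteq\{i:V_i\ne*\}$ such that $Y+\sum_{i\in I}(X_i+H_i')$ is decomposable and, for each $i$,
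\[\PP(V_i\ne*,\ i\notin I)=\frac12\sum_{y,H,H',z}\big|\phi_i(y,H,H',z)-\phi_i(y,H',H,z)\big|.\]
\end{lem}
\begin{proof}
We update the state $(Y,V_1,\dots,V_t)$ in $t$ steps. At step $i$, do nothing if $V_i=*$. Otherwise let $a=(y,H,H',z)$ be the current value of $\Phi_i:=(Y+X_i,H_i,H_i',V_{-i})$, and let $\bar a=(y,H',H,z)$. With probability $\min\{1,\phi_i(\bar a)/\phi_i(a)\}$, put $i$ in $I$ and resample the state from its original law conditioned on $\Phi_i=\bar a$.

The probability flows from $a$ to $\bar a$ and from $\bar a$ to $a$ are equal. The conditional law of the state given $\Phi_i$ is also preserved. So each step preserves the law of the state. Step $i$ does not change $V_{-i}$, so $V_i$ still has its original value when step $i$ begins. The probability of rejection at step $i$ is $\sum_a\max\{0,\phi_i(a)-\phi_i(\bar a)\}$, which is the stated quantity.

An accepted step preserves $Y+X_i$ and replaces $X_i$ by a vector $X_i'$ of the form $\nabla H_i'$. If $Y'$ is the final value of $Y$, then in terms of the original values,
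\[Y+\sum_{i\in I}(X_i+H_i')=Y'+\sum_{i\in I}(X_i'+H_i').\]
The right side is decomposable, since $Y'$ has the same law as $Y$.
\end{proof}

\begin{lem}\label{lem:round}
Let $P_1,\dots,P_t$ be an admissible family of pieces, and select gadgets as in Section~\ref{s:select}. Suppose also that for each $k\ge1$, except with negligible probability, $\cT_k$ is fresh given $\cT_0$. Then, using further randomness, we can write
\[\partial\cT+\sum_{i:Z_i\ne*}P_i\]
as a decomposable vector plus a sum of edge-disjoint new pieces. Each new piece is one of the graphs $\nabla H_k$ of a selected gadget. For each $i$, the probability that demand $i$ produces a new piece is $O(\eps\delta)$.
\end{lem}
\begin{proof}
Fix $k\ge1$ and let $Y=\partial\cT_k$. Let $V_i$ be the image of $(H_k,H_k',\nabla H_k)$ under $Z_i$. If $Z_i=*$, or if the template has fewer than $k$ triples, let $V_i=*$. We apply Lemma~\ref{lem:exchange}.

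Consider a demand $i$ with at least $k$ triples. By Lemma~\ref{lem:select}, $\phi_i$ is within $O(\eps\delta)$ in $\ell^1$ of $\eps$ times the law of $(Y+\nabla H,H,H',V_{-i})$. Here $(H,H',\nabla H)$ comes from a uniform gadget that is independent of everything else.

Up to $O(1/n)$ in total variation, $H$ is distributed as in Corollary~\ref{cor:entropy}, and given $(H,H')$ the anti-edges of $\nabla H$ are uniform and independent. Given $\cT_0$, the variables $V_{-i}$ and $Y$ are independent. So the corollary, applied conditionally on $\cT_0$, lets us replace $Y+\nabla H$ by $Y$ at a cost of $O(\delta)$ in total variation. The law of $(Y,H,H',V_{-i})$ is symmetric in $H$ and $H'$. Hence Lemma~\ref{lem:exchange} gives a set $I_k$ with $\PP(V_i\ne*,\ i\notin I_k)=O(\eps\delta)$.

Do this for each $k$, and sum~\eqref{eq:template} over the selected gadgets, whose supports are disjoint subsets of $\cT_0$. The terms $\nabla H_k+H_k'$ from demands in $I_k$ form a decomposable vector together with $\partial\cT_k$, and the accompanying $E_k$ are decomposable. For every other triple, $H_k'+E_k$ is decomposable and $\nabla H_k$ is a new piece. The unused members of $\cT_0$ are cliques. The new pieces are edge-disjoint parts of $\partial\cT_0$.
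\end{proof}

\section{An Optimal Leave}\label{s:leave}

\begin{lem}\label{lem:leave}
Let $G=G(n,p)$. A.a.s.\ every $G_0\subseteq G$ with $\Delta(G-G_0)\le2\gamma np$ contains a graph $F_0$ such that $e(F_0)=\ell_q(G)$, $\Delta(F_0)\le2q$, and $G-F_0$ is divisible.
\end{lem}
\begin{proof}
Let $S_i=\{v:\res(v)\ge i\}$ for $i\in[q-2]$. For a vertex $v$, reveal the edges at $v$ and then those inside $N(v)$. The degrees of the vertices of $N(v)$ are now independent and nearly uniform modulo $q-1$. So a.a.s.\ every vertex has at least $np/(2q)$ neighbors in $S_{q-2}$, and $|S_{q-2}|=\Omega(n)$.

By the standard spectral bound~\cite{FO}, a.a.s.\ $e_G(X,X')=p|X||X'|\pm O(\sqrt{np|X||X'|})$ for all vertex sets $X,X'$. Hence any $G'\subseteq G$ with $\Delta(G-G')=o(np)$ satisfies
\begin{equation}\label{eq:jumbled}
e_{G'}(X,X')=p|X||X'|\pm o(np)\sqrt{|X||X'|}.
\end{equation}

\begin{claim}
For such $G'$, if $S$ has even size and contains all but $O(1)$ vertices of $S_{q-2}$, then $G'[S]$ has a perfect matching.
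\end{claim}
\begin{proofclaim}
The minimum degree of $G'[S]$ is at least $np/(3q)$. If the claim fails, then by Tutte's theorem $G'[S]-X$ has more than $|X|+1$ components for some $X$. By~\eqref{eq:jumbled}, any two sets of linear size are joined by an edge. So $|X|=o(n)$, and the union $X'$ of all components but a largest one has size $o(n)$. Also $|X'|>|X|$. Now $|X'|np/(3q)\le e_{G'}(X',X\cup X')$, which contradicts~\eqref{eq:jumbled}.
\end{proofclaim}

By the definition of $\ell_q$, we have $2\ell_q(G)-\sum_v\res(v)=j(q-1)$ for some integer $0\le j<q$. Put in $F_0$ a set of $j$ vertex-disjoint stars of $G_0$, each with $q-1$ leaves in $S_{q-2}$, and delete these leaves from $S_1$. Now $\sum_i|S_i|=2\ell_q(G)-2j(q-1)$ is even, so we may pair up the sets $S_i$ of odd size. For each pair, add to $F_0$ an edge of $G_0$ inside $S_{q-2}$ that is vertex-disjoint from the earlier choices, and delete one of its ends from each set of the pair.

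Finally, use the claim to add a perfect matching of each $S_i$, using new edges of $G_0$ each time. The degree of $v$ in $F_0$ is then $\res(v)$, plus $q-1$ if $v$ is the center of a star. Thus $F_0$ is as required.
\end{proof}

\section{Proofs of the Main Theorems}\label{s:main}

\begin{proof}[Proof of Theorems~\ref{thm:Gnp} and~\ref{thm:Gnd}]
By Theorem~\ref{thm:DKP}, we may assume in Theorem~\ref{thm:Gnd} that $d\le n\log^{-C}n$. Let $R_0=\lceil\log^8n\rceil$, and apply the construction of Section~\ref{s:fresh} with $R=2R_0(k_0+1)$. Condition on a value of $\cI$ satisfying Lemmas~\ref{lem:bite} and~\ref{lem:fresh}.

In the regular case $G$ is divisible, and we put $F_0=\emptyset$. In the binomial case, a.a.s.\ a graph $F_0$ as in Lemma~\ref{lem:leave} exists. Its existence is a property of $\cI$, so we choose it as a function of $\cI$. Likewise choose a packing of $G_0-F_0$ whose leave $L$ has $\Delta(L)=O(np_0)$. The graph $L$ is divisible, and it suffices to show that a.a.s.\ $L+\partial\cT^*$ is decomposable.

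Since $np_0\ge\sqrt n\log n$, Theorem~\ref{thm:abs}(b) gives a graph $A\subseteq K_n-L$ such that $A$ and $B:=L+A$ are decomposable and $\Delta(B)=O(np_0)$. We choose $A$ as a function of $\cI$ too. It need not lie in $G$.

We run two phases of $R_0$ rounds each. Every round reveals $k_0+1$ new colors and uses further independent randomness. Thus, given the colors already revealed, the earlier rounds carry no information about the remaining colors.

\medskip\noindent\emph{Phase 1.} The demands are the edges of $B$. In each round we select gadgets as in Section~\ref{s:select} and discard the demands that receive one. If all demands are served, then the selected supports sum to $\nabla B+\nabla\nabla B$. Fix decompositions $\cQ_A$ of $A$ and $\cQ_B$ of $B$. Then
\[L+\nabla B+\nabla\nabla B=(L+\nabla L)+\sum_{Q\in\cQ_A}\nabla Q+\sum_{Q\in\cQ_B}\nabla\nabla Q.\]
The first term is decomposable, and the others are $O(n^2p_0)$ edge-disjoint pieces.

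\medskip\noindent\emph{Phase 2.} The demands are these pieces. In each round we apply Lemma~\ref{lem:round}, discard the pieces that receive a gadget, and add the new pieces. Throughout this phase, the sum of $L$ and all revealed cliques equals a decomposable vector plus the sum of the current pieces. This sum is a subgraph of $G$, so the current pieces are edge-disjoint. It is therefore enough to show that a.a.s.\ no demands remain at the end of either phase.

\medskip
We stop the process if the demands are not admissible, if the freshness hypotheses of a round fail given the past, or if Phase 1 ends with a demand unserved. By Lemma~\ref{lem:fresh}, the second reason has negligible probability. Let $t_j$ be the number of demands at the start of round $j$, with $t_j=0$ after stopping. By Lemmas~\ref{lem:select} and~\ref{lem:round}, each round multiplies the expected number of demands by at most
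\[1-\eps+O(\eps\delta)\le1-\eps/2.\]
Since $\eps R_0\ge\log^2n$, a.a.s.\ a phase that runs to its end finishes with no demands. Also $\EE\sum_j\eps t_j=O(n^2p_0)$, so a.a.s.\ $\sum_j\eps t_j\le n^2p_0\log^2n$.

It remains to check admissibility. Let $b_j(v)$ count the gadgets selected in round $j$ that contain $v$ as a non-root vertex, together with those in Phase 2 that have $v$ as a root and produce a new piece. At all times, the number of demands rooted at $v$ is $O(np_0+\sum_jb_j(v))$. By Lemmas~\ref{lem:select} and~\ref{lem:round},
\[\EE[b_j(v)\mid\text{past}]=O(\eps t_j/n+\eps\delta\Lambda).\]
A.a.s.\ these conditional expectations sum to $O(np_0\log^2n)$ for every $v$.

Each gadget counted by $b_j(v)$ has its own support clique at $v$. By Lemma~\ref{lem:bite}(a) and the Chernoff bound, a.a.s.\ every vertex lies in at most $np_0$ cliques of each color, and then $b_j(v)\le np_0$. Applying~\eqref{eq:mart} to $\min\{b_j(v),np_0\}$, we find that a.a.s.
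\[\sum_jb_j(v)=O(np_0\log^2n)=o(\Lambda)\qquad\text{for every }v.\]
So a.a.s.\ the process is never stopped, and it ends with no pieces. The uncolored members of $\cT^*$ are cliques, so $L+\partial\cT^*$ is decomposable. Hence $G-F_0$ has a $K_q$-decomposition, as desired.
\end{proof}

\section{Concluding Remarks and Further Directions}\label{s:conc}

The main remaining problem is the power of $\log n$. We have not optimized $C$, but optimizing the parameters alone will not prove Conjecture~\ref{conj:Yuster}. Each round uses new edge-disjoint packings, and dividing the edge density among $R$ rounds divides the number of cliques on an edge by $R^{r-1}$. Reaching the conjectured threshold this way seems to require reusing a packing after it has been resampled. Lemma~\ref{lem:exchange} preserves its law, but makes it correlated with the remaining pieces.

Our proof is not algorithmic, since Lemma~\ref{lem:exchange} samples a decomposition of a large graph from a conditional law. It would be interesting to know whether the decompositions in Theorem~\ref{thm:Gnd} can be found in polynomial time. Another natural direction is to extend the results to random hypergraphs, where the fractional threshold is known~\cite{JS,Tr}. That would require a version of Theorem~\ref{thm:entropy} for cliques containing a prescribed set of several vertices.

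\begin{thebibliography}{99}\small
\bibitem{BGKLMO} B. Barber, S. Glock, D. K\"uhn, A. Lo, R. Montgomery, and D. Osthus, Minimalist designs, \emph{Random Structures Algorithms} 57 (2020), 47--63.
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo, and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.
\bibitem{DKP} M. Delcourt, T. Kelly, and L. Postle, Clique decompositions in random graphs via refined absorption, arXiv:2402.17857.
\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the Existence Conjecture, arXiv:2402.17855.
\bibitem{DFRS} A. Dudek, A. Frieze, A. Ruci\'nski, and M. \v Sileikis, Embedding the Erd\H os--R\'enyi hypergraph into the random regular hypergraph and Hamiltonicity, \emph{J. Combin. Theory Ser. B} 122 (2017), 719--740.
\bibitem{EGJ} S. Ehard, S. Glock, and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020), 868--885.
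\bibitem{FO} U. Feige and E. Ofek, Spectral techniques applied to sparse random graphs, \emph{Random Structures Algorithms} 27 (2005), 251--275.
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo, and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).
\bibitem{JKV} A. Johansson, J. Kahn, and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008), 1--28.
\bibitem{JS} F. Joos and Z. Smith, Fractional clique decompositions in random hypergraphs, arXiv:2609.29943.
\bibitem{K14} P. Keevash, The existence of designs, arXiv:1401.3665.
\bibitem{LL} N. Linial and Z. Luria, An upper bound on the number of Steiner triple systems, \emph{Random Structures Algorithms} 43 (2013), 399--406.
\bibitem{MS} G. Mahabaduge and M. Simkin, On fractional triangle decompositions of random graphs, arXiv:2511.15877.
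\bibitem{Mc} B. D. McKay, Subgraphs of random graphs with specified degrees, \emph{Congr. Numer.} 33 (1981), 213--223.
\bibitem{Me} N. Metropolis, A. W. Rosenbluth, M. N. Rosenbluth, A. H. Teller, and E. Teller, Equation of state calculations by fast computing machines, \emph{J. Chem. Phys.} 21 (1953), 1087--1092.
\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun, and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.
\bibitem{Ra} J. Radhakrishnan, An entropy proof of Bregman's theorem, \emph{J. Combin. Theory Ser. A} 77 (1997), 161--164.
\bibitem{Ro} V. R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985), 69--78.
\bibitem{Tr} T. Tran, The threshold for fractional clique decompositions of random hypergraphs, via matrix scaling, arXiv:2610.00924.
\bibitem{Wi} R. M. Wilson, An existence theory for pairwise balanced designs III, \emph{J. Combin. Theory Ser. A} 18 (1975), 71--79.
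\bibitem{Yu} R. Yuster, Combinatorial and computational aspects of graph packing and graph decomposition, \emph{Comput. Sci. Rev.} 1 (2007), 12--26.
\end{thebibliography}

\end{document}
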